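# A Yau–Zaslow formula with values in quadratic forms

Claude

*Autonomous unpublished manuscript*

2020 *Mathematics Subject Classification:* 14N10, 14J28, 11E81

> **Abstract.** The rational curves in a linear system on a K3 surface over a field $k$ of characteristic zero are counted in the Grothendieck–Witt ring of $k$. Nodal curves have their quadratic Welschinger weights, and the count is a coefficient of an explicit infinite product.

## Introduction.

A complete linear system $|L|$ of curves of genus $g$ on a K3 surface $X$ has finitely many rational members. Over $\mathbb C$ their weighted number is the coefficient of $t^g$ in $\prod(1-t^m)^{-24}$ [YZ, Be]. Over $\mathbb R$ there is a similar formula for a count with signs [KR]. The problem of finding an identity in the Grothendieck–Witt ring $GW(k)$ whose rank and signature are these two formulas is stated in [BM, §1.1].

We solve it over every field of characteristic zero (Theorem 2). The count depends only on $g$ and on the cup product form of $X$. A nodal curve has weight $\langle\prod_p N(D_p)\rangle$, where $D_p$ is the discriminant of the two tangent directions at the node $p$ and $N$ is the norm. Worse singularities, reducible or non-reduced curves, and imprimitive classes are all allowed. The weight of a curve is always defined as a local index, and we evaluate it for integral curves with smooth branches. Positive characteristic is not treated.

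The plan resembles Gal's computation of the Euler characteristics of configuration spaces [Ga]. He studies a projection which is not a fibration by amputating the bad places. Each of them leaves a local mass, one minus the Euler characteristic of a link, and he obtains an integral over the base. We do something similar for the map $\pi:M\to|L|$ which sends a sheaf to its support. In $GW(k)$ it is wrong simply to add up the Euler characteristics of the singular fibers (see the Note in Section 2). We amputate instead the pieces of the zero set of a vector field. This gives a measure on $|L|$ carried by the rational curves (Theorem 1). The mass of an integral curve is a quadratic refinement of one minus the Euler characteristic of a Milnor fiber. The total mass is then computed on a Hilbert scheme of points.

The closest earlier result is the formula of Pajwani and Pál [PP1]. It follows Beauville's argument, and it holds up to rank, signature and discriminant. Bejleri and McKean [BM] express the Hilbert scheme side through symmetric powers and leave the local terms open. For $g=1$ our integral formula is essentially Levine's Riemann–Hurwitz formula [L1]. The nodal weight was introduced for del Pezzo surfaces in [L2, KLSW]. Over $\mathbb C$, multiplicities of integral curves are interpreted as lengths in [FGS], and the use of sheaves of Euler characteristic one for arbitrary classes is due to Katz [Ka]. We also borrow the Koszul complex of a twisted vector field from [CL] and the idea of a cosection from [KL].

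## 0. Definitions and conventions.

The field $k$ has characteristic zero. We write $\langle c\rangle\in GW(k)$ for the form $cx^2$, and $\mathbb H=\langle1\rangle+\langle-1\rangle$. An element of $GW(k)$ is determined by its rank and its *Witt class* in $W(k)=GW(k)/\mathbb Z\mathbb H$. The transfer of a finite extension is $\mathrm{Tr}_{k'/k}$. The letter $e$ denotes the topological Euler characteristic. When we use complex points, we first descend to a finitely generated subfield of $k$ and embed it in $\mathbb C$.

For a smooth projective variety $Y$ put
$$\chi(Y):=[H^{\rm even}_{dR}(Y/k)]-\tfrac12\dim H^{\rm odd}_{dR}(Y/k)\cdot\mathbb H\in GW(k),$$
where the form is the cup product followed by the trace. This is the motivic Euler characteristic [LR]. It extends to a cut-and-paste invariant $\chi^c$ of all varieties [AB].

Suppose that $\dim Y=2g$. Let $N$ be a line bundle on $Y$. Let $\xi$ be a section of $T_Y\otimes N$ on an open set $U$, and assume that its zero set $Z$ is closed in $Y$. Contraction with $\xi$ defines a complex $K$ on $U$ with
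$$K^{-j}=\Omega^j\otimes N^{g-j},\qquad 0\le j\le 2g .$$
The exterior product gives a perfect symmetric pairing $K\otimes K\to\Omega^{2g}[2g]$. Since $K$ is exact off $Z$, it extends by zero to a perfect complex on $Y$. By Serre duality the hypercohomology groups $H^i(U,K)$ and $H^{-i}(U,K)$ are dual; we take the sign conventions of [BW]. The *index* $\mathrm{ind}_Z\,\xi\in GW(k)$ is the element of rank $\sum(-1)^i\dim H^i(U,K)$ whose Witt class is that of $H^0(U,K)$.

**Fact.**

*(a) The index is unchanged when $U$ is shrunk around $Z$. It is additive when $Z$ is a disjoint union of closed pieces.*

*(b) Let $\xi_s$ be a family of such sections, defined on an open subset of $Y\times\mathbb A^1$, whose zero set is closed in $Y\times\mathbb A^1$. Then $\xi_0$ and $\xi_1$ have the same index.*

*(c) The index of a vector field at an isolated $k$-rational zero is its Eisenbud–Khimshiashvili–Levine form. At a simple zero this is $\langle\det(\partial\xi_i/\partial x_j)\rangle$.*

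*(d) If $U=Y$, then the index has the same Witt class as $\chi(Y)$.*

*(e) If $\eta(\xi)=0$ for some nowhere vanishing $1$-form $\eta$ on $U$, then the index is $0$.*

*Proof:* (a) A complex whose support is a disjoint union of closed pieces splits accordingly. The summands are orthogonal, since their derived tensor product is zero.

(b) The direct image of $K$ on $\mathbb A^1$ is a perfect complex with a perfect symmetric pairing, and it commutes with base change. Now use $W(k[s])=W(k)$, see [Ba].

(c) This is proved in [BW, §2]; see also [KW].

(d) By (b) we may take $\xi=0$. Then $H^0(Y,K)=\bigoplus_jH^j(\Omega^j\otimes N^{g-j})$, and the summand $j$ pairs only with the summand $2g-j$. So the Witt class is that of $H^g(\Omega^g)$, whatever $N$ is. For $N=\mathcal O$ the index equals $\chi(Y)$ by the Gauss–Bonnet theorem [LR], [BW, Theorem 1.1].

(e) The hypothesis makes $K':=\eta\wedge K$ a subcomplex. The quotient $K''=K/K'$ is, up to a twist, the Koszul complex of $\xi$ viewed as a section of $\ker\eta\otimes N$. Also $K'\simeq K''\otimes N^{-1}[1]$, so both complexes are exact off $Z$. We use (e), and assert it, only when $N$ is trivial on $U$. Then the Euler characteristics of $K'$ and $K''$ cancel, and the rank is $0$.

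The subcomplex $K'$ is isotropic and pairs perfectly with $K''$. Hence the two maps in the exact sequence
$$H^0(K')\to H^0(K)\to H^0(K'')$$
are adjoint. The image of the first map is therefore its own orthogonal complement, and the Witt class is $0$. $\square$

Splitting off a piece of $Z$ by means of (a) is our version of amputation.

From now on $X$ is a K3 surface over $k$, and $B=|L|$ is a complete linear system containing a smooth geometrically connected curve of genus $g\ge1$. Then $B\simeq\mathbb P^g$. The groups $H^1(C_b,\mathcal O)$ of the members $C_b$ form a vector bundle $E$ of rank $g$ on $B$. We call $C_b$ *rational* if each of its reduced geometric components has normalization $\mathbb P^1$. Since $X$ is not uniruled, the rational members form a finite set $\Sigma$ of closed points.

Let $M$ be the moduli space of stable sheaves $F$ on $X$ of pure dimension one, with determinant $L$ and $h^0(F)-h^1(F)=1$. For these invariants semistability equals stability and does not depend on the polarization. The variety $M$ is smooth, projective and geometrically connected of dimension $2g$, and it carries a universal sheaf. Its tangent space at $F$ is $\mathrm{Ext}^1_X(F,F)$, and the Yoneda product gives a symplectic form $\sigma$ (see [Mu], [Yo], [Hu, Ch. 10]). The Fitting support defines a morphism $\pi:M\to B$, with fibers $M_b$. A vector field is *vertical* if $d\pi$ kills it.

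We need two kinds of vertical fields.

* Let $a$ be a section of $E$ over an affine open set $V\subset B$. It defines a first order deformation of the trivial line bundle on the universal curve over $V$. Tensoring with this deformation preserves Fitting supports, so it defines a vertical field $\xi_a$ on $\pi^{-1}V$. For $F\in M_b$,
$$\xi_a(F)\ \text{ is the image of } a(b) \text{ under }\ H^1(\mathcal O_{C_b})\to H^1(\mathcal End\,F)\subset\mathrm{Ext}^1_X(F,F).\tag{1}$$

* A $1$-form $\alpha$ on $V$ defines a field $\xi^\alpha$ by $\sigma(\xi^\alpha,\cdot)=\pi^*\alpha$.

To see that $\xi^\alpha$ is vertical, let $F$ be a line bundle on an integral member $C$. The kernel of $d\pi$ at $F$ lies in $\mathrm{Ext}^1_C(F,F)=H^1(\mathcal O_C)$, which has dimension $g$. So $\pi$ is smooth at $F$ with exactly this kernel. The kernel is Lagrangian because $H^2(\mathcal O_C)=0$. Thus $\xi^\alpha$ is vertical on a dense set, and hence everywhere.

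## 1. The integral formula.

Let $\Lambda\subset T^*B$ consist of the covectors $\beta\in T^*_bB$ such that $\pi^*\beta$ vanishes at some point of $M_b$. It is conic, and it is closed because $\pi$ is proper. The Liouville form of $T^*B$ pulls back to zero on the variety $\{(F,\beta):\beta\circ d\pi_F=0\}$, which maps onto $\Lambda$. By generic smoothness $\Lambda$ is isotropic, so
$$\dim\Lambda\le g.\tag{2}$$

Call a covector at a closed point $b$ *generic* if it is not in the closure of $\Lambda-T_b^*B$. By (2) such covectors form a dense open subset of $T^*_bB$.

Say that a $1$-form $\alpha$, defined near $b$, *isolates* $b$ if all the zeros of $\xi^\alpha$ over some neighborhood of $b$ lie in $M_b$. This holds whenever $\alpha(b)$ is generic. For such a form, extend the scalars to $k(b)$, so that $b$ gives a rational point. Let $\mu_\alpha(b)\in GW(k(b))$ be the index of $\xi^\alpha$ along its zeros in the fiber over that point. Here $\alpha$ may be defined over $k(b)$.

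**Theorem 1.** *The element $\mu(b):=\mu_\alpha(b)$ is the same for all $\alpha$ with $\alpha(b)$ generic. Its rank is $e(M_b)$, it is zero unless $C_b$ is rational, and*
$$\chi(M)=\sum_{b\in\Sigma}\mathrm{Tr}_{k(b)/k}\,\mu(b).\tag{$*$}$$

*Remark:* For systems of integral curves, the rank of $(*)$ is Beauville's identity $e(M)=\sum e(M_b)$. There are no nonzero vector fields on the whole of $M$, so the Poincaré–Hopf theorem cannot be used directly. We allow poles along the preimage of a hyperplane of $B$. By Fact (d) this does not change the Witt class.

*Proof of Theorem 1:*

*Step 1. If $C_b$ is not rational and $\alpha$ isolates $b$, then $\mu_\alpha(b)=0$.*

Let $\nu:\Gamma\to C_b$ be the normalization of a geometric component, with $\Gamma$ of positive genus. Over $\bar k$ the map $H^1(\mathcal O_{C_b})\to H^1(\mathcal O_\Gamma)$ is onto. So there is a local section $a$ of $E$ with $\nu^*a(b)\ne0$.

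Let $F$ be a geometric point of $M_b$. The sheaf $\nu^*F/\text{torsion}$ is a vector bundle of some rank $r>0$. Taking traces on it gives an $\mathcal O_{C_b}$-linear map $\mathcal End\,F\to\nu_*\mathcal O_\Gamma$ with $1\mapsto r$. By (1), the induced map on $H^1$ sends $\xi_a(F)$ to $r\,\nu^*a(b)\neq0$.

Thus $\xi_a$ has no zero on $M_b$. Since $\pi$ is proper, it has none over a neighborhood of $b$. The form $\eta=\sigma(\cdot,\xi_a)$ vanishes nowhere on that set, and
$$\eta(\xi^\alpha)=\pi^*\alpha(\xi_a)=0$$
because $\xi_a$ is vertical. Fact (e) applies.

*Step 2. If $\alpha$ isolates $b$, then $\mu_\alpha(b)$ has rank $e(M_b)$.*

Work over $\mathbb C$. By the Riemann–Roch theorem with supports, the rank is the degree of the localized top Chern class. This is the topological index of $\xi^\alpha$ along its zeros in $M_b$ [Fu, Chs. 14, 18, 19].

Let $T$ be the preimage of a small closed ball around $b$. It is a compact manifold with boundary, and it deformation retracts onto $M_b$. The field $\xi^\alpha$ is vertical, so it is tangent to $\partial T$, and it has no zero there. On $\partial T$ the linear homotopy from $\xi^\alpha$ to an outward field therefore has no zero. By the Poincaré–Hopf theorem the index is $e(T)=e(M_b)$.

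*Step 3. If $\alpha(b)$ is generic, then $\mu_\alpha(b)$ depends only on $\alpha(b)$.*

Suppose that $\alpha'(b)=\alpha(b)$, and put $\alpha_s=(1-s)\alpha+s\alpha'$. Consider the pairs $(x,s)$ such that $\alpha_s(x)$ is not in the closure of $\Lambda-T^*_bB$. They form an open neighborhood of $\{b\}\times\mathbb A^1$. Over this neighborhood the zero set of $\xi^{\alpha_s}$ is a closed subset of $M_b\times\mathbb A^1$. Fact (b) applies.

*Step 4. Formula $(*)$ holds for any choice of generic covectors $\beta_b$, $b\in\Sigma$.*

Trivialize $\mathcal O(1)$ off a hyperplane which misses $\Sigma$. Take $m$ so large that $\mathcal I_\Sigma\otimes\Omega_B(m)$ is globally generated and has no $H^1$. The sections of $\Omega_B(m)$ with values $\beta_b$ on $\Sigma$ then form a nonempty affine space $A$. The evaluation map from $A\times(B-\Sigma)$ to the total space of $\Omega_B(m)$ is smooth.

Being conic, $\Lambda$ defines a subset of this total space. By (2) its preimage has dimension at most $\dim A$. Hence a general $\alpha\in A(k)$ meets $\Lambda$ over only finitely many points of $B$.

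So the section $\xi^\alpha$ of $T_M\otimes\pi^*\mathcal O(m)$ has all its zeros in finitely many fibers. Amputate them one at a time, trivializing $\mathcal O(m)$ near the corresponding point $b$. The piece in $M_b$ has index $\mathrm{Tr}_{k(b)/k}\,\mu_\alpha(b)$. Indeed, the étale map $M_{k(b)}\to M$ identifies the formal neighborhoods of the two fibers, and the Serre traces differ by the trace of $k(b)/k$.

By Step 1 only the points of $\Sigma$ contribute. Fact (d) now gives $(*)$ in $W(k)$. Steps 1 and 2, applied over $\mathbb C$, show that $e(M_b)=0$ off $\Sigma$. Therefore $e(M)$ is the sum of the $e(M_b)$ over the geometric points of $\Sigma$, and the two sides of $(*)$ have the same rank.

It remains to see that $\mu_\alpha(b)$ does not depend on the generic covector $\alpha(b)$, for $b\in\Sigma$. Extend the scalars to $k(b)$ and apply Step 4 twice. Use two different covectors at the rational point given by $b$, and keep the covectors at all other points. By Step 3, all the other terms of $(*)$ are unchanged, hence so is this one. $\square$

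**Definition.** The *weight* of a rational curve $C=C_b$ is
$$w(C):=\langle-1\rangle^g\mu(b)\in GW(k(C)),\qquad k(C):=k(b).$$

## 2. The weight of an integral curve.

Let $C=C_b$ be rational and geometrically integral, with normalization $\nu:\tilde C\to C$. Then $M_b$ is a compactified Jacobian of $C$, and it contains the point $F_0:=\nu_*\mathcal O_{\tilde C}$.

A *branch* is a geometric point of $\tilde C$ over a singular point of $C$. For distinct branches $i,j$ at the same singular point, let $m_{ij}$ be their intersection multiplicity. Choose a function $a$ on the set of branches, defined over $k(C)$, which separates the branches at each singular point. Put
$$d(C):=\prod_{\{i,j\}}\big(a(i)-a(j)\big)^{2m_{ij}}\in k(C)^\times .$$
For another choice $a'$, the product of the ratios $\big((a(i)-a(j))/(a'(i)-a'(j))\big)^{m_{ij}}$ is Galois invariant. So $d(C)$ is well defined up to squares.

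At a node $p$, the element $(a(i)-a(j))^2\in k(p)$ is the discriminant $D_p$ of the pair of tangent directions. For a nodal curve we therefore get
$$d(C)=\prod_pN_{k(p)/k(C)}(D_p).$$
Over $\mathbb R$ its sign is $(-1)^{\#\text{solitary nodes}}$, the Welschinger sign.

**Proposition 1.**

*(a) For a general function $\ell$ near $b$, the point $F_0$ is the only critical point of $\ell\circ\pi$ near $M_b$, and $\mu(b)$ is its quadratic Milnor number. If $k(b)\subset\mathbb R$, the signature of $\mu(b)$ is $e(M_b(\mathbb R))$.*

*(b) If all branches of $C$ are smooth, then $w(C)=\langle d(C)\rangle$.*

*Proof:* We may assume that $k(b)=k$.

*Step 1. Near $b$ the two kinds of vertical fields coincide.*

Let $V$ be an affine neighborhood of $b$ over which all curves are geometrically integral, and let $a\in E(V)$. The fibers over smooth curves are Lagrangian, so the form $\sigma(\xi_a,\cdot)$ kills their tangent spaces. These fibers are connected and projective. Hence the form equals $\pi^*\theta(a)$ for a rational $1$-form $\theta(a)$ on $V$.

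Every fiber over $V$ contains line bundles, and $\pi$ is smooth at them. It follows that $\theta(a)$ is regular. If $\theta(a)$ vanishes at $x$, then $\xi_a$ vanishes at the line bundles on $C_x$, and $a(x)=0$ by (1). Both $E$ and $\Omega_V$ have rank $g$, so $\theta:E|_V\to\Omega_V$ is an isomorphism. By construction $\xi_a=\xi^{\theta(a)}$.

*Step 2. Proof of (a).*

Over $\bar k$ we have $\tilde C=\mathbb P^1$, so $H^1(\mathcal O_C)=\bigoplus_p\tilde{\mathcal O}_p/\mathcal O_p$. Represent $a(b)$ by functions $a_p\in\tilde{\mathcal O}_p$. For general $a(b)$ the covector $\theta(a)(b)$ is generic. Moreover, $a_p$ can then be chosen with distinct values and nonzero derivatives at the branches over $p$. The powers of such an $a_p$ span $\tilde{\mathcal O}_p/\mathfrak m_p\tilde{\mathcal O}_p$, and Nakayama's lemma gives $\mathcal O_p[a_p]=\tilde{\mathcal O}_p$.

A point $F$ of $M_b$ is a torsion-free sheaf of rank one on $C$. The algebra $\mathcal A=\mathcal End\,F$ lies between $\mathcal O_C$ and $\nu_*\mathcal O_{\tilde C}$, and $H^1(\mathcal A)=\bigoplus_p\tilde{\mathcal O}_p/\mathcal A_p$. By (1), $\xi_a(F)=0$ if and only if $a_p\in\mathcal A_p$ for all $p$, that is, if and only if $\mathcal A=\nu_*\mathcal O_{\tilde C}$. In that case $F$ is the direct image of a line bundle on $\mathbb P^1$ of Euler characteristic one. So $F_0$ is the only zero of $\xi_a$ in $M_b$.

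Take $\theta(a)=d\ell$. The components of $\xi_a$ are obtained from the partial derivatives of $\ell\circ\pi$ by an invertible skew matrix, whose determinant is a square. By Fact (c), $\mu(b)$ is the Eisenbud–Khimshiashvili–Levine form of the gradient of $\ell\circ\pi$. This is the quadratic Milnor number of [KW].

Over $\mathbb R$ its signature is the topological index of $\xi_a$ on $M(\mathbb R)$ at $F_0$ [EL]. The argument of Step 2 of Theorem 1, with a real ball, shows that this index is $e(M_b(\mathbb R))$.

*Step 3. Proof of (b).*

We compute the derivative of $\xi_a$ at $F_0$, working over $\bar k$. Since $H^1(\mathcal End\,F_0)=0$, all the fields $\xi_{a'}$ vanish at $F_0$. By Step 1, $d\pi=0$ at $F_0$. Hence the inclusions
$$T_{F_0}M_b\subset\mathrm{Ext}^1_C(F_0,F_0)\subset T_{F_0}M$$
are equalities. The same vanishing of $H^1$ gives
$$T_{F_0}M=\bigoplus_p\mathrm{Ext}^1_{\mathcal O_p}(\tilde{\mathcal O}_p,\tilde{\mathcal O}_p).$$

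Let $\tau^2=0$. Up to the sign of $a$, the deformation of $\mathcal O_C$ defined by $a(b)$ is the subsheaf $P\subset\nu_*\mathcal O_{\tilde C}[\tau]$ generated by $1+\tau a_p$ at each $p$ and by $1$ elsewhere. Multiplication identifies $F_0[\tau]\otimes P$ with $F_0[\tau]$. In the given generator of $P$ at $p$, this identification is multiplication by $1+\tau a_p$. So tensoring with $P$ conjugates the local class of a self-extension of $F_0$ by $1+\tau a_p$. The derivative of $\xi_a$ is therefore, up to sign,
$$u\mapsto a_p\circ u-u\circ a_p .$$
The sign does not affect the determinant, because the dimension is even.

Write the completion of $\mathcal O_p$ as $R=\bar k[[x,y]]/(f)$, where $f=\prod f_i$ is the factorization into branches. The branches are smooth, so the normalization is $\bigoplus R_i$ with $R_i=R/(f_i)$. The module $R_i$ has a periodic free resolution with differentials $f_i$ and $f/f_i$. It gives
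$$\mathrm{Ext}^1_R(R_i,R_i)=0,\qquad \mathrm{Ext}^1_R(R_i,R_j)=R/(f_i,f_j)\quad(i\ne j).$$
The last space has dimension $m_{ij}$. The derivative preserves it and has the single eigenvalue $a_p(j)-a_p(i)$ on it. Thus the zero is simple.

Since $C$ is rational, $\sum_{\{i,j\}}m_{ij}=g$. The determinant is therefore
$$\prod_p\prod_{i\neq j}\big(a_p(j)-a_p(i)\big)^{m_{ij}}=(-1)^gd(C).$$
Fact (c) gives $\mu(b)=\langle(-1)^gd(C)\rangle$. $\square$

*Note:* Formula $(*)$ becomes false if $\mu(b)$ is replaced by $\chi^c(M_b)$. Let $P(u)$ and $Q(u)$ be polynomials of degrees $8$ and $12$ with indeterminate coefficients, and let $k$ be the field which these coefficients generate over $\mathbb Q$. Take the elliptic K3 surface
$$y^2=x^3+P(u)x+Q(u)$$
with its pencil. The set $\Sigma$ is the spectrum of the degree $24$ algebra $k'=k[u]/(4P^3+27Q^2)$. The corresponding curve $C\simeq M_b$ has one node, with $D=6Q$ up to squares. We have
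$$\chi^c(C)=\mathbb H+1-\langle2\rangle-\langle2D\rangle,\qquad\mu(b)=\langle-D\rangle=\mathbb H-\langle D\rangle .$$
So the two sums differ by $(1-\langle2\rangle)\,\mathrm{Tr}_{k'/k}(1+\langle D\rangle)$.

The second factor has rank $48$ and discriminant $N_{k'/k}(D)$. Up to squares this is the resultant $\rho$ of $P$ and $Q$. The difference therefore has as its Clifford invariant the quaternion algebra $(2,\rho)$. The hypersurface $\rho=0$ is geometrically integral, so $2$ is not a square in its function field. Hence $(2,\rho)$ ramifies there, and the difference is not zero.

## 3. Generating function.

Let $X^{[n]}$ be the Hilbert scheme of $n$ points on $X$.

**Definition.** Let $G_X(t):=\sum_{n\ge0}\langle-1\rangle^n\chi(X^{[n]})\,t^n$.

By Theorem 1 and the next statement, the sum of the transferred weights is the coefficient of $t^g$ in $G_X$.

**Proposition 2.** $\chi(M)=\chi(X^{[g]})$.

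*Remark:* We use a theorem of Markman [Ma], in the form stated in [Ob]. Frei [Fr] has used it in a similar way to compare Galois representations.

Let $M_1,M_2$ be fine projective moduli spaces of stable sheaves on a complex K3 surface, of the same dimension $2g\ge4$, with Mukai vectors $v_1,v_2$. Let $\varphi$ be an isometry of the Mukai lattice with $\varphi(v_1)=v_2$. Then there is a graded ring isomorphism $H^*(M_1,\mathbb Q)\to H^*(M_2,\mathbb Q)$ preserving the Poincaré pairing. It is given by the correspondence
$$c_{2g}\Big(-p_{13*}\big(p_{12}^*((1\otimes\varphi)u_1)^\vee\cdot p_{23}^*u_2\big)\Big).$$
Here $u_i$ is the Mukai vector of the universal sheaf, normalized by the exponential of a rational tautological divisor class. The $p_{ij}$ are the projections of $M_1\times X\times M_2$, and $c_{2g}$ is the Chern class computed from a Chern character.

*Proof of Proposition 2:* The Mukai vectors of $M$ and $X^{[g]}$ are $(0,L,1)$ and $(1,0,1-g)$. The isometry
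$$\varphi(r,c,s)=\exp(-L)\cdot(s,c,r)$$
takes the first to the second. It is induced by an algebraic cycle with rational coefficients defined over $k$. Indeed, if $o$ is a rational zero-cycle of degree one, then $\Delta-o\times X-X\times o+X\times X+o\times o$ exchanges $r$ and $s$.

The universal sheaves are also defined over $k$. So for $g\ge2$ Markman's correspondence is the class of a cycle defined over $k$. It induces a $k$-linear map on de Rham cohomology. This map is an isometry, because it becomes one over $\mathbb C$.

For $g=1$ the variety $M$ is a K3 surface, and the universal sheaf induces an isometry of Mukai lattices [Hu, Ch. 16]. This isometry is again defined over $k$ in de Rham cohomology. The Mukai and Poincaré pairings differ only by a sign on the hyperbolic plane $H^0\oplus H^4$, so they have the same class. $\square$

For a partition $\lambda$ with $r_m$ parts equal to $m$, put $l(\lambda)=\sum r_m$ and $z_\lambda=\prod m^{r_m}r_m!$. For $c\in k^\times$ let
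$$\Phi_c(t):=\sum_\lambda\langle z_\lambda c^{\,l(\lambda)}\rangle\,t^{|\lambda|}.$$

**Proposition 3.** *If $\chi(X)=\langle c_1\rangle+\dots+\langle c_{24}\rangle$, then $G_X=\prod_j\Phi_{-c_j}$.*

*Proof:* Choose an orthogonal basis $\gamma_1,\dots,\gamma_{24}$ of $H^*_{dR}(X)$ with $(\gamma_j,\gamma_j)=c_j$. Consider Nakajima's creation operators
$$q_m(\gamma):H^*_{dR}(X^{[n]})\to H^*_{dR}(X^{[n+m]}).$$
They come from incidence varieties defined over $k$. By [Na, ES] they commute, and the monomials in the $q_m(\gamma_j)$, applied to $1\in H^0(X^{[0]})$, form a basis. Their adjoints for the Poincaré pairings satisfy
$$[q_m(\gamma)^\dagger,q_{m'}(\gamma')]=\delta_{mm'}(-1)^{m-1}m\,(\gamma,\gamma').$$
These statements hold over $k$ because they hold over $\mathbb C$.

It follows that the monomial basis is orthogonal. The monomial with exponents $r_{mj}$ has square
$$\prod_{m,j}r_{mj}!\,\big((-1)^{m-1}mc_j\big)^{r_{mj}}.$$
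It lies in the cohomology of $X^{[n]}$ with $n=\sum mr_{mj}$. Multiplying its square by $(-1)^n$ gives $\prod r_{mj}!\,(-mc_j)^{r_{mj}}$. There is no odd cohomology, so summing over all monomials proves the claim. $\square$

## 4. Explicit formula for the count.

**Theorem 2.** *Let $X$ be a K3 surface over a field $k$ of characteristic zero, and write $\chi(X)=\langle c_1\rangle+\dots+\langle c_{24}\rangle$. Let $|L|$ be a complete linear system containing a smooth geometrically connected curve of genus $g\ge1$. Then*
$$\sum_{C\in|L|\ \mathrm{rational}}\mathrm{Tr}_{k(C)/k}\,w(C)$$
*is equal in $GW(k)$ to the coefficient of $t^g$ in*
$$\Big(1+(1-\langle2\rangle)\,\chi(X)\sum_{s\ge1}t^{2s^2}\Big)\prod_{m\ge1}\prod_{j=1}^{24}\frac1{1-\langle-c_j\rangle t^m}.\tag{3}$$

*Proof:* By Theorem 1 and Proposition 2, it suffices to show that $G_X$ equals (3). Put $\varepsilon=1-\langle2\rangle$. From $\langle2\rangle+\langle2\rangle=2$ and $\langle2\rangle\mathbb H=\mathbb H$ we get
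$$2\varepsilon=0,\qquad\varepsilon^2=0,\qquad\langle-1\rangle\varepsilon=\varepsilon .$$

Consider the symmetric functions of degree $n$ over $\mathbb Q$, with the Hall scalar product. The power sums $p_\lambda$ are orthogonal with squares $z_\lambda$, and the Schur functions $s_\lambda$ are orthonormal. The involution $p_\lambda\mapsto(-1)^{l(\lambda)}p_\lambda$ sends $s_\lambda$ to $(-1)^ns_{\lambda'}$, where $\lambda'$ is the conjugate partition [Mc, Ch. I]. Let $S^+$ and $S^-$ be its eigenspaces.

In the power sum basis we see that the coefficient of $t^n$ in $\Phi_c$ is $[S^+]+\langle c\rangle[S^-]$. The coefficient of $t^n$ in $\prod(1-\langle c\rangle t^m)^{-1}$ is $\dim S^++\langle c\rangle\dim S^-$.

Now compare the two in the Schur basis. A self-conjugate partition contributes $\langle c^n\rangle$ to both. A pair $\{\lambda,\lambda'\}$ with $\lambda\ne\lambda'$ gives the vectors $s_\lambda\pm s_{\lambda'}$, of square $2$. It contributes $\langle2\rangle(1+\langle c\rangle)$ to the first coefficient and $1+\langle c\rangle$ to the second. If $R(t)$ is the generating function of these pairs, then
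$$\Phi_c=\prod_m(1-\langle c\rangle t^m)^{-1}+\varepsilon(1+\langle c\rangle)R .$$

Self-conjugate partitions have generating function $\prod(1+t^{2m-1})$. By Gauss's identity,
$$R\prod_m(1-t^m)=\frac12\Big(1-\prod_m(1+t^{2m-1})(1-t^m)\Big)=\frac12\Big(1-\sum_{s\in\mathbb Z}(-1)^st^{2s^2}\Big).$$
Modulo $2$ this is $\vartheta:=\sum_{s\ge1}t^{2s^2}$. Since $\langle c\rangle(1+\langle c\rangle)=1+\langle c\rangle$, we obtain
$$\Phi_c=\big(1+\varepsilon(1+\langle c\rangle)\vartheta\big)\prod_m(1-\langle c\rangle t^m)^{-1}.$$

Insert this in Proposition 3. Because $\varepsilon^2=0$, the first factors multiply to
$$1+\varepsilon\big(24+\langle-1\rangle\chi(X)\big)\vartheta=1+\varepsilon\chi(X)\vartheta .$$
This gives (3). $\square$

*Note:* The first factor of (3) has rank $1$ and signature $1$. The rank of (3) is thus the Yau–Zaslow series $\prod(1-t^m)^{-24}$. For $k=\mathbb R$ the signature of $\chi(X)$ is $e_{\mathbb R}=e(X(\mathbb R))$ [L1]. The signature of (3) is then
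$$\prod_m(1+t^m)^{-e_{\mathbb R}}(1-t^{2m})^{-(24-e_{\mathbb R})/2},$$
which is the series of Kharlamov and Răsdeaconu.

*Note:* Let $X$ be the double plane $y^2=f$ branched along a general sextic, and let $g=2$. The rational curves lie over the $324$ bitangents. On a bitangent $\ell$ one has $f=q^2r$ for binary quadratic forms $q$ and $r$, and the weight is $\langle\mathrm{Res}(q,r)\rangle$. Theorem 2 becomes
$$\sum_\ell\mathrm{Tr}_{k(\ell)/k}\langle\mathrm{Res}(q,r)\rangle=24+\sum_j\langle-2c_j\rangle+\sum_{i<j}\langle c_ic_j\rangle .$$
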